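\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rot}{\mathsf{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}
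\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}

\title[A strong categorical Torelli theorem for hypersurfaces]{Rigid matrix factorizations and a strong categorical Torelli theorem for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a smooth Fano hypersurface of degree $d\geq3$. Suppose that $d\nmid n+1$, that is, the Kuznetsov component $\Ku(X)$ is not Calabi--Yau. We prove that every exact equivalence from $\Ku(X)$ to the Kuznetsov component of another Fano hypersurface comes from a unique isomorphism of the hypersurfaces, up to rotation and shift. We assume neither a Fourier--Mukai kernel nor compatibility with the rotation functors. This determines the autoequivalence group of $\Ku(X)$. For $d\mid n+1$ the same conclusion holds for equivalences that commute with one power of the rotation functor other than a shift. Without this condition it fails for general quartic sixfolds and cubic tenfolds.
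\end{abstract}

\maketitle

\section{Introduction}
The reconstruction theorem of Bondal and Orlov \cite{BO} has two parts. A smooth Fano variety is determined by its derived category, and every equivalence between two such derived categories is built from an isomorphism, a line bundle and a shift. For a smooth complex hypersurface $X\subset\PP^n$ of degree $3\leq d\leq n$, one may ask whether both parts hold for the much smaller Kuznetsov component
$$\Ku(X)=\la\cO_X,\cO_X(1),\dots,\cO_X(n-d)\ra^{\perp}\subset D^b(X).$$
The role of the line bundle is then played by the \emph{rotation functor}
$$\Rot(E)=\mathrm{Cone}\big(\mathrm{R}\Gamma(X,E(1))\otimes\cO_X\to E(1)\big),$$
an autoequivalence of $\Ku(X)$ with $\Rot^d\cong[2]$.

The first part is the \emph{categorical Torelli problem}. Lin and Zhang \cite{LZ1} showed that if $X,X'\subset\PP^n$ have degree $d$ and $\gcd(n+1,d)=1$, then the existence of a Fourier--Mukai equivalence $\Ku(X)\simeq\Ku(X')$ implies $X\cong X'$. The condition has since been weakened to $d\nmid n+1$ \cite{LRZ,LZ3}. These proofs recover the Jacobian ring from the Serre algebra, and they do not describe the equivalence. In this article we prove the second part, in the whole range $d\nmid n+1$ and for arbitrary exact equivalences.

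\subsection{Main results}
All categories and functors are $\CC$-linear. We call an exact equivalence $\Ku(X)\to\Ku(X')$ \emph{standard} if it is isomorphic, as an exact functor, to $g_*\circ\Rot^a[b]$ for an isomorphism $g\colon X\to X'$ and integers $a,b$.

\begin{thm}\label{main}
Let $X\subset\PP^n$ and $X'\subset\PP^{n'}$ be smooth hypersurfaces of degrees $3\leq d\leq n$ and $3\leq d'\leq n'$. Assume $d\nmid n+1$. If $\Phi\colon\Ku(X)\to\Ku(X')$ is an exact equivalence, then $(n',d')=(n,d)$ and
$$\Phi\cong g_*\circ\Rot^a[b]$$
for a unique isomorphism $g\colon X\to X'$ and a unique $(a,b)\in\ZZ^2/\ZZ(d,-2)$. In particular, $\Phi$ is of Fourier--Mukai type and commutes with the rotation functors.
\end{thm}

\begin{cor}\label{aut}
If $d\nmid n+1$, the group of exact autoequivalences of $\Ku(X)$ is
$$\Aut(\Ku(X))\cong\begin{cases}\Aut(X)\times\ZZ,& d\text{ odd},\\ \Aut(X)\times\ZZ\times\ZZ/2,& d\text{ even}.\end{cases}$$
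\end{cor}

\begin{rem}
Put $m=\gcd(n+1,d)$. The Serre functor and the shift generate the same group as $\Rot^m$ and the shift. So an equivalence commutes with $\Rot$ for formal reasons only when $m=1$. The main difficulty in Theorem~\ref{main} is the case $m>1$, which begins with quartic fourfolds.
\end{rem}

When $d\mid n+1$ the Serre functor is a shift. Our method still characterizes the standard equivalences.

\begin{thm}\label{power}
Let $X,X'\subset\PP^n$ be smooth hypersurfaces of degree $3\leq d\leq n$. An exact equivalence $\Phi\colon\Ku(X)\to\Ku(X')$ is standard if and only if $\Phi\circ\Rot^j\cong\Rot^j\circ\Phi$ for some integer $j$ not divisible by $d$.
\end{thm}

The hypothesis $d\nmid n+1$ cannot be removed from Theorem~\ref{main}, because non-isomorphic cubic fourfolds can have equivalent Kuznetsov components \cite{Per}. Excluding cubic fourfolds, or even all cubics, is not enough.

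\begin{prop}\label{sharp}
If $X$ is a general quartic sixfold or a general cubic tenfold, then $\Ku(X)$ has a Fourier--Mukai autoequivalence which is not standard.
\end{prop}

We do not determine the full list of pairs $(n,d)$ with $d\mid n+1$ for which non-standard equivalences exist.

Here is the idea of the proof. We identify $\Ku(X)$ with the category of graded matrix factorizations of the equation $\omega$ of $X$, and show that the image $E$ of the residue field under an equivalence is again the residue field, up to twist and shift. The Serre functor tells us the groups $\Hom(E,E(a)[b])$ for $m\mid a$. This is enough to deform $E$ to a factorization of the \emph{zero} polynomial without changing any of its Ext groups. The deformed object is rigid, hence $\SL_{n+1}$-equivariant. Its extreme weight space for $\mathrm{diag}(1,0,\dots,0,-1)$ then produces too many Ext classes, unless $E$ is the residue field. Finally, an equivalence which preserves the twists of the residue field preserves all modules of finite length, and these determine it.

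\subsection{Related work}
The categorical Torelli theorem for cubic threefolds is due to Bernardara, Macr\`i, Mehrotra and Stellari \cite{BMMS}. Huybrechts and Rennemo \cite{HR} and Pirozhkov \cite{Pir} recover a hypersurface from the pair $(\Ku(X),\Rot)$, and \cite{LZ2} extends this to many other Fano varieties. For Fourier--Mukai equivalences, the implication $\Ku(X)\simeq\Ku(X')\Rightarrow X\cong X'$ with $d\nmid n+1$ was proved by Lin, Rennemo and Zhang \cite{LRZ}, apart from quartics in $\PP^{4k+1}$. Those were settled in \cite{LZ3}, which also treats $d\mid n+1$ for large $d$. We do not use these results.

The closest predecessors of Corollary~\ref{aut} are the descriptions of the Fourier--Mukai autoequivalences for cubic threefolds by Liu \cite{Liu} and by Feyzbakhsh, Liu and Zhang \cite{FLZ}. Proposition~\ref{sharp} is analogous to the construction of spherical objects on cubic sevenfolds by Iliev and Manivel \cite{IM}.

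Several of our tools are classical. The deformation in Lemma~\ref{remove} is a system of higher homotopies in the sense of Shamash and Eisenbud \cite{Eis}. The passage to the exterior algebra is the correspondence of \cite{BGG}. The principle that rigid objects are equivariant is familiar for exceptional objects, see for instance \cite{Pol}.

\subsection{Organization of the article}
Section~\ref{sec_mf} recalls graded matrix factorizations. Section~\ref{sec_rigid} characterizes the residue field. In Section~\ref{sec_torelli} we prove Theorem~\ref{main} and Corollary~\ref{aut}, and in Section~\ref{sec_power} we prove Theorem~\ref{power}. The appendix proves Proposition~\ref{sharp}.

\section{Graded matrix factorizations}\label{sec_mf}
Put $N=n+1$, so that $3\leq d<N$. Let $V$ be a vector space with basis $e_1,\dots,e_N$ and dual basis $x_1,\dots,x_N$. Let $S=\CC[x_1,\dots,x_N]$, let $\omega\in S_d$ be the equation of $X$, and put $R=S/(\omega)$. We write $\gr R$ for the category of finitely generated graded $R$-modules and $\gr_0R$ for those of finite length. The residue field is $k$, and $k_i=k(-i)$ is its copy in degree $i$. Let
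$$\pi\colon D^b(\gr R)\to\cT=D^b(\gr R)/\mathrm{Perf}$$
be the projection to the graded singularity category. We often omit $\pi$ from the notation. Primes denote the corresponding data for $X'$.

Since $(d)\cong[2]$ on $\cT$, twists and shifts are indexed by the group
$$L=\ZZ^2/\ZZ(d,-2).$$
For $\lambda=(a,b)\in L$ and $E\in\cT$ put
$$E\la\lambda\ra=E(a)[b],\qquad\End^\lambda(E)=\Hom(E,E\la\lambda\ra),\qquad\phi(\lambda)=\frac{2a}{d}+b.$$
For a divisor $m$ of $d$, let $L_m=\{(a,b)\in L: m\mid a\}$. In $L$-graded algebras, signs and commutators are governed by the parity of $b$. We give $x_i$ the degree $(1,0)$. In the exterior algebra $\Lambda=\bigwedge V$ we give $e_i$ the degree $(-1,1)$.

Let $P$ be a positively graded polynomial ring and let $W\in P_d$, possibly zero. A \emph{matrix factorization} of $W$ is a finitely generated free $L$-graded $P$-module $F$ with an endomorphism $\delta$ of degree $(0,1)$ such that $\delta^2=W$. Its endomorphisms form an $L$-graded dg algebra $\cEnd_P(F)$ with differential $[\delta,-]$. Differentiating the identity $\delta^2=W$ shows that the partial derivatives of $W$ act null-homotopically on $F$.

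We use the following standard results.

\begin{thm}\label{facts}
\leavevmode
\begin{enumerate}
\item \cite{Buc,Orl,BFK} The category $\cT$ is equivalent to the homotopy category of matrix factorizations of $\omega$, to the absolute derived category of factorizations with finitely generated components, and to the stable category of graded maximal Cohen--Macaulay $R$-modules. If $F$ represents $E$ and $M\in\gr R$, then naturally
$$\Hom_\cT(E,M\la\lambda\ra)=H^\lambda(\Hom_S(F,M)).$$
\item \cite{Orl}, \cite[Theorem 6.13]{BFK} There is an exact equivalence $\cT\simeq\Ku(X)$ under which the twist $(1)$ corresponds to $\Rot$.
\item \cite[Theorem 1.2]{FK} The Serre functor of $\cT$ is $(-N)[N]$.
\end{enumerate}
\end{thm}

The $S$-module $\End^\bullet(E)=\bigoplus_\lambda\End^\lambda(E)$ is the cohomology of $\cEnd_S(F)$. It is finitely generated and killed by the Jacobian ideal, hence finite-dimensional.

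Suppose $(n',d')=(n,d)$. The Picard group of $X$ is torsion free and its canonical bundle is $\cO_X(d-N)$. So isomorphisms $g\colon X\to X'$ correspond to isomorphisms of graded rings $R'\to R$, up to rescaling the variables. The construction of the equivalence in (2) is natural in $R$, so $g_*$ corresponds to restriction of scalars. From now on we work in $\cT$.

Suppose that $\omega=\sum_{i\leq r}x_iq_i$, so that $\omega$ vanishes on the subspace $U=\{x_1=\dots=x_r=0\}$ of $V$. The module $\CC[U]$ is represented by the Koszul factorization $F_U$ of the pairs $(x_i,q_i)$, see \cite{Eis,Dyc}. Writing $\iota_i$ for contraction with $x_i$, we have
\begin{equation}\label{koszul}
\begin{split}
\Hom_S(F_U,\CC[U])&=\Big(\CC[U]\otimes{\textstyle\bigwedge}(V/U),\ \pm{\textstyle\sum_{i\leq r}}\,q_i|_U\,\iota_i\Big),\\
\Hom_S(F_U,k)&=\big({\textstyle\bigwedge}(V/U),\,0\big).
\end{split}
\end{equation}

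\begin{lem}\label{extk}
\leavevmode
\begin{enumerate}
\item $\End^\bullet(k)=\Lambda$. That is, $\End^{(-j,j)}(k)=\bigwedge^jV$ for $0\leq j\leq N$, and all other $\End^\lambda(k)$ vanish. In particular, $k\la\lambda\ra\cong k$ only for $\lambda=0$.
\item Let $i<j$. Then $\Hom_\cT(k_i,k_j)=0$. The map $\Ext^b_{\gr R}(k_i,k_j)\to\Hom_\cT(k_i,k_j[b])$ is bijective for $b=1$ and injective for $b=2$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is \eqref{koszul} for $U=0$. The identification does not depend on the $q_i$: as $d\geq3$, two choices give factorizations related by an isomorphism which is the identity modulo $(x_1,\dots,x_N)$.

The maps in (2) are injective for all $b$, because Tate's minimal resolution of $k$ is a quotient of the minimal periodic complex defined by the Koszul factorization. If $\Hom_\cT(k_i,k_j[b])\neq0$, then $2(i-j)+db=r(d-2)$ for some $r\geq0$ with $r\equiv b\pmod 2$. This is impossible for $b=0$. For $b=1$ it forces $j=i+1$ and $r=1$, and then both groups equal $V$.
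\end{proof}

\section{Rigid objects and the residue field}\label{sec_rigid}

\begin{thm}\label{recognition}
Let $m<d$ be a positive divisor of $d$. Let $E\in\cT$ be an object with $\End^0(E)=\CC$ such that $p\colon E\to E(m)$ is zero for every $p\in S_m$. If $m>1$, assume moreover that
\begin{equation}\label{vanishing}
\begin{gathered}
\End^{(0,1)}(E)=0,\\
\End^\lambda(E)=0\quad\text{for all }\lambda\in L_m\setminus\{0\}\text{ with }\phi(\lambda)\leq0.
\end{gathered}
\end{equation}
Then either $E\cong k\la\lambda\ra$ for some $\lambda\in L$, or
$$\dim\End^{(-j,j)}(E)>\binom Nj\qquad\text{for all }0<j<N.$$
\end{thm}

\subsection{Removing the potential}

\begin{lem}\label{remove}
Let $E$ be as in Theorem~\ref{recognition}, with $m>1$. There is a matrix factorization $F_0$ of $0$ over $S$ such that the cohomology of $\cEnd_S(F_0)$ is isomorphic to $\End^\bullet(E)$ as an $L$-graded $S$-module.
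\end{lem}
\begin{proof}
Let $(F,\delta)$ represent $E$. Choose a basis $p_1,\dots,p_s$ of $S_m$ and new variables $t_1,\dots,t_s$ of degree $(d-m,0)$, and put $p_t=\sum t_ip_i$.

\emph{Step 1.} We construct an operator $\delta_t=\delta+\delta_1+\delta_2+\cdots$ of degree $(0,1)$ on $F[t]$, with $\delta_r$ homogeneous of order $r$ in $t$, such that
$$\delta_t^2=W:=\omega+p_t+Q(t).$$
Here $Q$ is a quadratic form with complex coefficients, and $Q=0$ unless $d=2m$.

Choose $\alpha_i$ with $[\delta,\alpha_i]=p_i$ and put $\delta_1=\sum t_i\alpha_i$. Let $r\geq2$, and suppose that $\delta_{<r}=\delta+\dots+\delta_{r-1}$ solves the equation in orders less than $r$. The term of order $r$ in $\delta_{<r}^2$ is $o_r=\sum_{0<i<r}\delta_i\delta_{r-i}$. The terms of lower order are central, so $[\delta_{<r},\delta_{<r}^2]=0$ gives $[\delta,o_r]=0$. The coefficients of $o_r$ are therefore cocycles of degree
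$$\lambda_r=(-r(d-m),2)\in L_m,\qquad\phi(\lambda_r)=2-2r(1-m/d)\leq2-r\leq0.$$
We have $\lambda_r=0$ only if $r=2$ and $d=2m$. In that case $o_2$ is cohomologous to a scalar quadratic form $Q(t)$, because $\End^0(E)=\CC$. In all other cases $o_r$ is a coboundary by \eqref{vanishing}. So $\delta_r$ exists. The process stops, because $\phi$ is bounded below on the degrees occurring in $\cEnd_S(F)$.

Write $\mathcal F=(F[t],\delta_t)$, and let $I\subset S[t]$ be the ideal of elements that act null-homotopically on $\mathcal F$. It contains all partial derivatives of $W$.

\emph{Step 2.} We show that $Q=0$ also when $d=2m$.

First, $I$ contains no nonzero quadratic form $Q'\in\CC[t]$. Suppose that $Q'=[\delta_t,u]$, with $u=u_0+u_1+\cdots$ expanded by order in $t$. The coefficients of $u_r$ have degree $(-rm,1)$. By \eqref{vanishing}, the groups $\End^{(0,1)}(E)$ and $\End^{(-m,1)}(E)$ vanish. Since $u_0$ is a cocycle, we can subtract a $\delta_t$-coboundary from $u$ to make $u_0=0$. Then $u_1$ is a cocycle, and in the same way we make $u_1=0$. Now $Q'=[\delta,u_2]$, which forces $Q'=0$ since $E\neq0$.

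For $t\in\CC^s$ define a linear form $c_t$ on $S_m$ by $c_t(p_i)=-\partial Q/\partial t_i$. As $\partial W/\partial t_i\in I$, we have
\begin{equation}\label{congruence}
p\equiv c_t(p)\pmod I\qquad\text{for all }p\in S_m.
\end{equation}
If $pq=p'q'$ with $p,q,p',q'\in S_m$, then the quadratic form $c_t(p)c_t(q)-c_t(p')c_t(q')$ lies in $I$, so it is zero. Thus the linear space $\{c_t\}$ lies in the cone over the $m$-th Veronese variety, which contains no projective line because $m>1$.

Suppose $Q\neq0$. Then $\{c_t\}$ is spanned by evaluation at some vector $v\neq0$. The bilinear form $c_t(p_{t'})$ is symmetric in $t$ and $t'$, so $c_t(p)=\kappa\,p_t(v)p(v)$ with $\kappa\neq0$. For any linear vector field $\xi$ on $V$, the ideal $I$ contains $\xi W=\xi\omega+\xi p_t$. By \eqref{congruence} this is congruent to the quadratic form
$$\kappa^2p_t(v)^2(\xi\omega)(v)+\kappa\,p_t(v)(\xi p_t)(v),$$
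which must vanish. Hence $\kappa\,p(v)(\xi\omega)(v)+(\xi p)(v)=0$ for all $p\in S_m$. Choose coordinates with $v=e_1$, and take $p=x_1^{m-1}x_2$ and $\xi=x_1\partial/\partial x_2$. We get $1=0$, a contradiction.

\emph{Step 3.} Now $p_i=\partial W/\partial t_i\in I$. Write $\omega=\sum p_iq_i$ with $q_i\in S_{d-m}$. Then $q_i\in I$, since $d-m\geq m$. Substituting $t_i=-q_i$ in $\mathcal F$ gives a factorization $F_0$ of $0$ over $S$. Let $\mathcal E=\cEnd_{S[t]}(\mathcal F)$, which is free over $S[t]$, and let $\Kos$ denote the Koszul complex over $S[t]$. Then
\begin{align*}
\cEnd_S(F_0)&\simeq\mathcal E\otimes\Kos(t_1+q_1,\dots,t_s+q_s),\\
\cEnd_S(F)&\simeq\mathcal E\otimes\Kos(t_1,\dots,t_s).
\end{align*}
The maps $t_i+q_i$ and $t_i$ are $S[t]$-linearly homotopic on $\mathcal E$, so their cones are isomorphic. Replacing one Koszul factor at a time shows that the right-hand sides are isomorphic.
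\end{proof}

\subsection{Rigid modules over the exterior algebra}
We refer to the usual grading of $\Lambda=\bigoplus\Lambda^j$ as the exterior degree.

\begin{prop}\label{exterior}
Let $H$ be an $L$-graded vector space with $2\leq\dim H<\infty$. Let $\theta\in\End(H)\otimes\Lambda^{\geq1}$ have degree $(0,1)$ and satisfy $\theta^2=0$. Let $\cA$ be the dg algebra $(\End(H)\otimes\Lambda,[\theta,-])$. If $H^{(0,1)}(\cA)=0$, then
$$\dim H^{(-j,j)}(\cA)>\binom Nj\qquad\text{for all }0<j<N.$$
\end{prop}
\begin{proof}
We view $\cA$ as the endomorphism algebra of the dg $\Lambda$-module $M=(H\otimes\Lambda,\theta)$.

\emph{Step 1: equivariance.} Let $\xi\in\mathfrak{sl}(V)$ act on $M$ through the factor $\Lambda$. Then $[\xi,\theta]$ is a cocycle in $\cA$ of degree $(0,1)$. So there is $u\in\cA$ of degree $0$ with $[\xi+u,\theta]=0$. The operators $\xi+u$ of this kind form a finite-dimensional Lie algebra which surjects onto $\mathfrak{sl}(V)$. By Levi's theorem the surjection splits. Thus $\SL(V)$ acts on $M$, compatibly with the grading, the $\Lambda$-module structure and $\theta$. Replace $H$ by an invariant graded complement of $M\Lambda^{\geq1}$ in $M$. We may then assume that $H$ is a graded representation of $\SL(V)$ and that $\theta$ is invariant.

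Let $h=\mathrm{diag}(1,0,\dots,0,-1)\in\mathfrak{sl}(V)$. Write $H_i$ for the eigenspaces of $h$ on $H$, and let $\ell\geq0$ be the largest eigenvalue. The smallest is $-\ell$.

If $\ell=0$, then $H$ is a trivial representation, so $\theta\in\End(H)\otimes\Lambda^N$. For $0<j<N$ the whole of $\End(H)\otimes\Lambda^j$ then survives in cohomology. The degree $0$ part of $\End(H)$ has dimension at least $2$, and we are done. From now on let $\ell>0$.

\emph{Step 2: the top eigenspace.} Let $V'=\la e_2,\dots,e_{N-1}\ra$ and $\Lambda'=\bigwedge V'$. The largest eigenvalue of $h$ on $\cA$ is $2\ell+1$, with eigenspace
$$\cA_{\mathrm{top}}=\Hom(H_{-\ell},H_\ell)\otimes\Lambda'e_1.$$
This is a direct summand of the complex $\cA$. Let $\theta'\in\End(H)\otimes\Lambda'$ be obtained from $\theta$ by setting $e_1=e_N=0$. Its coefficients commute with $h$, so it restricts to elements $\theta_\pm\in\End(H_{\pm\ell})\otimes\Lambda'$ with $\theta_\pm^2=0$.

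Only $\theta'$ contributes to the differential of $\cA_{\mathrm{top}}$. Indeed, a term of $\theta$ that contains $e_1$ annihilates $\cA_{\mathrm{top}}$ on both sides. So does a term that contains $e_N$ but not $e_1$, because its coefficient maps each $H_i$ to $H_{i+1}$.

The element of $\SL(V)$ with $e_1\mapsto e_N$, $e_N\mapsto-e_1$ which fixes $V'$ preserves $\theta'$. It induces an isomorphism $w\colon H_{-\ell}\to H_\ell$ of degree $0$ with $w\theta_-=\theta_+w$. Hence $b\mapsto bwe_1$ is an isomorphism of complexes, of degree $(-1,1)$, from
$$\cB=(\End(H_\ell)\otimes\Lambda',[\theta_+,-])$$
to $\cA_{\mathrm{top}}$. The hypothesis on $\cA$ therefore gives $H^{(1,0)}(\cB)=0$.

\emph{Step 3: $\theta_+=0$.} For $2\leq i\leq N-1$ the contraction $\iota_i$ is an odd derivation of the algebra $\cB$, of degree $(1,-1)$. Applying it to $\theta_+^2=0$ shows that $\iota_i\theta_+$ is a cocycle of degree $(1,0)$. So $\iota_i\theta_+=[\theta_+,u_i]$ for some $u_i\in\cB$, and
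$$\sum_ie_i\,\iota_i\theta_+=-\Big[\theta_+,\sum_ie_iu_i\Big].$$
Suppose that $\theta_+\neq0$, and let $r\geq1$ be the least exterior degree occurring in it. The operator $\sum e_i\iota_i$ multiplies by the exterior degree, so the left side has a nonzero component of exterior degree $r$. The right side has only components of exterior degree greater than $r$. This is a contradiction.

\emph{Step 4: counting weights.} The differential of $\cA_{\mathrm{top}}$ is now zero. So for $0<j<N$ the element $we_1e_2\cdots e_j$ gives a nonzero class in the $\SL(V)$-module $H^{(-j,j)}(\cA)$. Let $\varepsilon_i$ be the weight of $e_i$ for the diagonal torus. The map $w$ acts on weights by the reflection in $\varepsilon_1-\varepsilon_N$, so it adds $\ell(\varepsilon_1-\varepsilon_N)$ to each weight of $H_{-\ell}$. Our class thus has weight
$$(\ell+1)\varepsilon_1+\varepsilon_2+\dots+\varepsilon_j-\ell\varepsilon_N.$$
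Since $\ell>0$, the orbit of this weight under the Weyl group has
$$N(N-1)\binom{N-2}{j-1}=j(N-j)\binom Nj>\binom Nj$$
elements, and all of them are weights of $H^{(-j,j)}(\cA)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{recognition}]
Let $m=1$, and let $F$ represent $E$. Every $x_i$ acts null-homotopically on $F$, so $F$ is a direct summand of $F\otimes\Kos(x_1,\dots,x_N)$. In the absolute derived category the latter is isomorphic to $F\otimes_Sk$. This is a complex of vector spaces, hence a finite sum of objects $k\la\lambda\ra$. As $\End^0(E)=\CC$, we get $E\cong k\la\lambda\ra$ for some $\lambda$.

Let $m>1$, and take $(F_0,\delta_0)$ from Lemma~\ref{remove}. Since $\End^\bullet(E)$ is finite-dimensional, a power of each $x_i$ acts null-homotopically on $F_0$. So the cohomology $H$ of $F_0$ is finite-dimensional.

Let $\cEnd_\CC(F_0)$ be the algebra spanned by the homogeneous $\CC$-linear endomorphisms of $F_0$, and put $\tau=\sum x_i\otimes e_i$. The Koszul complex $(\cEnd_\CC(F_0)\otimes\Lambda,[\tau,-])$ computes $\Ext_S(F_0,F_0)$ for the underlying free module. It is therefore a finite resolution of $\cEnd_S(F_0)$. Hence $\cEnd_S(F_0)$ is quasi-isomorphic to the endomorphism complex of the dg $\Lambda$-module $(F_0\otimes\Lambda,\delta_0+\tau)$.

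Choose a $\CC$-linear contraction of $(F_0,\delta_0)$ onto $H$. The perturbation $\tau$ raises the exterior degree, so the homological perturbation lemma applies. It gives a $\Lambda$-linear homotopy equivalence
$$(F_0\otimes\Lambda,\delta_0+\tau)\simeq(H\otimes\Lambda,\theta),\qquad\theta\in\End(H)\otimes\Lambda^{\geq1}.$$
Thus $\End^\bullet(E)$ is the cohomology of $(\End(H)\otimes\Lambda,[\theta,-])$, as an $L$-graded vector space. In particular $H\neq0$.

If $\dim H\geq2$, Proposition~\ref{exterior} gives the inequalities. If $\dim H=1$, then $\End^\bullet(E)\cong\Lambda$. Since $d\geq2m\geq4$, this vanishes in degree $(1,0)$. So $S_1$ acts as zero on $E$, and the case $m=1$ applies.
\end{proof}

\section{Strong categorical Torelli theorem for Fano hypersurfaces}\label{sec_torelli}

\subsection{The image of the residue field}

\begin{lem}\label{natural}
Let $0<a\leq d-2$. Every natural transformation $z\colon\Id\to(a)$ of functors on $\cT$ vanishes on all $k_i$.
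\end{lem}
\begin{proof}
After conjugating by a twist, it suffices to consider $k$. By Lemma~\ref{extk}, $\End^{(a,0)}(k)=0$ unless $a=d-2$. In that case $(a,0)=(-2,2)$, and $z_k$ is a bivector $\beta\in\bigwedge^2V$. For $v\in V$, let $\eta(v)\in V$ be the contraction of $\beta$ with the differential $\mathrm d\omega(v)\in V^*$.

Let $v\neq0$ satisfy $\omega(v)=0$. Choose coordinates with $v=e_N$, and write $\omega=\sum_{i<N}x_iq_i$. Put $U=\CC v$. The quotient map $\rho\colon\CC[U]\to k$ is represented by the inclusion of Koszul factorizations. So $z_k\rho$ is the image $\bar\beta$ of $\beta$ in $\bigwedge^2(V/U)$. By naturality, $z_k\rho=\rho(a)z_{\CC[U]}$. By \eqref{koszul}, this means that $\bar\beta$ is the constant term of a cocycle in $\CC[x_N]\otimes\bigwedge(V/U)$. Up to sign, the differential of this complex is $x_N^{d-1}$ times contraction with $\mathrm d\omega(v)$. Hence this contraction kills $\bar\beta$, that is, $\eta(v)\in\CC v$.

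The polynomial map $v\mapsto v\wedge\eta(v)$ thus vanishes on $\{\omega=0\}$. It has degree $d$, so it equals $\omega(v)\gamma$ for a constant bivector $\gamma$. Then $v\wedge\gamma=0$ for all $v$, and $\gamma=0$ because $N\geq3$. So $\eta(v)$ is proportional to $v$ for all $v\neq0$. Now $\mathrm d\omega(v)$ vanishes on $\eta(v)$ by skew-symmetry, while by Euler's formula it does not vanish on $v$ if $\omega(v)\neq0$. Therefore $\eta=0$. The partial derivatives of $\omega$ are linearly independent, so $\beta=0$.
\end{proof}

\begin{prop}\label{image}
Suppose $(N',d')=(N,d)$, and let $m<d$ be a positive divisor of $d$. Let $\Phi\colon\cT\to\cT'$ be an exact equivalence with $\Phi\circ(m)\cong(m)\circ\Phi$. Then there is $\lambda\in L$ such that $\Phi(k_i)\cong k'_i\la\lambda\ra$ for all $i$.
\end{prop}
\begin{proof}
Put $E=\Phi(k_i)$. Then $\End^\lambda(E)\cong\End^\lambda(k)$ for $\lambda\in L_m$. If $m>1$, then $d\geq4$, and \eqref{vanishing} follows from Lemma~\ref{extk}. Multiplication by $p\in S_m$ on $\cT'$ is transported by $\Phi$ to a natural transformation $\Id\to(m)$ on $\cT$. As $m\leq d-2$, Lemma~\ref{natural} shows that $p$ acts as zero on $E$. Finally $\dim\End^{(-m,m)}(E)=\binom Nm$ and $0<m<N$. Theorem~\ref{recognition} gives $\Phi(k_i)\cong k'\la\lambda_i\ra$ for some $\lambda_i\in L$.

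The space $\Hom(k_i,k_{i+1}[1])$ has dimension $N$. So $\lambda_{i+1}-\lambda_i+(0,1)=(-j_i,j_i)$ with $j_i\in\{1,N-1\}$. Comparing dimensions for $\Hom(k_i,k_{i+2}[2])$ gives $\binom N{j_i+j_{i+1}}=\binom N2>1$. Hence $j_i+j_{i+1}<N$, so all $j_i$ equal $1$ and $\lambda_i=\lambda_0-(i,0)$.
\end{proof}

\subsection{Equivalences preserving the residue field}

\begin{defn}
A \emph{tower} in $\cT$, or in $D^b(\gr R)$, is a sequence of distinguished triangles
$$Y_{i+1}\xrightarrow{\ \sigma_i\ }Y_i\xrightarrow{\ \rho_i\ }U_i\otimes k_i\xrightarrow{\ \epsilon_i\ }Y_{i+1}[1],\qquad i\in\ZZ,$$
where the $U_i$ are finite-dimensional vector spaces, almost all zero, and $Y_i=0$ for $i\gg0$. A morphism of towers consists of maps $\psi_i\colon Y_i\to\widetilde Y_i$ and linear maps $u_i\colon U_i\to\widetilde U_i$ which form morphisms of triangles.
\end{defn}

The category of towers in $D^b(\gr R)$ is equivalent to $\gr_0R$: a module $M$ corresponds to $Y_i=M_{\geq i}$ and $U_i=M_i$.

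\begin{lem}\label{towers}
\leavevmode
\begin{enumerate}
\item Given two towers in either category, a map $\psi\colon Y_i\to\widetilde Y_i$ with $\psi\sigma_i=0$ and $\tilde\rho_i\psi=0$ is zero.
\item The functor $\pi$ induces an equivalence from $\gr_0R$ to the category of towers in $\cT$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\psi=\beta\rho_i$ with $\beta\colon U_i\otimes k_i\to\widetilde Y_i$. The composite $\tilde\rho_i\beta$ is given by a linear map $u\colon U_i\to\widetilde U_i$. The restriction of $\beta$ to $\ker(u)\otimes k_i$ factors through $\widetilde Y_{i+1}$, so it vanishes, because $\Hom(k_i,k_j)=0$ for $j>i$. Therefore $\beta=\gamma\tilde\rho_i\beta$ for some $\gamma$, and $\psi=\gamma\tilde\rho_i\psi=0$.

(2) By Lemma~\ref{extk}, the five lemma and induction on the length,
\begin{equation}\label{ext1}
\Ext^1_{\gr R}(k_i,M)\xrightarrow{\ \sim\ }\Hom_\cT(k_i,M[1])
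\end{equation}
for every $M\in\gr_0R$ concentrated in degrees greater than $i$.

In either category, a morphism of towers is built by descending induction on $i$. A pair $(\psi_{i+1},u_i)$ can be completed by some $\psi_i$ if and only if $\psi_{i+1}[1]\,\epsilon_i=\tilde\epsilon_iu_i$, and $\psi_i$ is then unique by (1). By \eqref{ext1}, this equation holds in $D^b(\gr R)$ if and only if it holds in $\cT$. So the functor is fully faithful.

A tower in $\cT$ is also lifted by descending induction. Once $Y_{i+1}$ is identified with a module in degrees greater than $i$, the class $\epsilon_i$ comes from an extension of modules by \eqref{ext1}. The triangle of this extension is isomorphic to the given one.
\end{proof}

\begin{lem}\label{extend}
Let $\Xi$ be an exact autoequivalence of $\cT$ such that $\Xi\pi\cong\pi$ as functors on $\gr_0R$. Then $\Xi\cong\Id$ as exact functors.
\end{lem}
\begin{proof}
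Let $M\in\gr R$, and let $F$ represent $E\in\cT$. For $r\gg0$ the complex $\Hom_S(F,M_{\geq r})$ vanishes in degrees $(0,0)$ and $(0,1)$. So $\Hom_\cT(E,M)\to\Hom_\cT(E,M/M_{\geq r})$ is bijective for $r\gg0$. In other words,
\begin{equation}\label{limit}
M=\varprojlim M/M_{\geq r}\qquad\text{in }\cT.
\end{equation}
Equivalences preserve limits, so the given isomorphism extends naturally to $\gr R$. Every object of $\cT$ is isomorphic to a maximal Cohen--Macaulay module, and every morphism in $\cT$ between such modules comes from $\gr R$. Hence $\Xi\cong\Id$ as additive functors.

Under this isomorphism, the commutation of $\Xi$ with the shift becomes a natural automorphism $z[1]$ of $[1]$, where $z\in\Aut(\Id)$. If $(\sigma,\rho,\epsilon)$ is a distinguished triangle, then so is $(\sigma,\rho,z[1]\epsilon)$. We must show that $z=1$.

Take a triangle $k_i\to Y\xrightarrow{\rho}k_{i-1}\xrightarrow{\epsilon}k_i[1]$ with $\epsilon\neq0$. Here $\rho\neq0$, because $k_{i-1}\not\cong k_i[1]$. The identity on the first two terms extends to a morphism between the two triangles. Its third component is a scalar $c$ with $c\rho=\rho$ and $c\,z_{k_i}[1]\,\epsilon=\epsilon$. So $z_{k_i}=1$. Lemma~\ref{towers}(1), applied to $z-1$, now shows by descending induction that $z=1$ on $\gr_0R$. By \eqref{limit}, $z=1$ on $\cT$.
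\end{proof}

\begin{prop}\label{standard}
Suppose $(N',d')=(N,d)$. Let $\Phi\colon\cT\to\cT'$ be an exact equivalence with $\Phi(k_i)\cong k'_i$ for all $i$. Then $\Phi\cong g_*$ for an isomorphism $g\colon X\to X'$.
\end{prop}
\begin{proof}
The functor $\Phi$ identifies the categories of towers in $\cT$ and $\cT'$, keeping the spaces $U_i$. By Lemma~\ref{towers} it induces an equivalence $\Theta\colon\gr_0R\to\gr_0R'$ with $\pi'\Theta\cong\Phi\pi$, together with natural identifications $(\Theta M)_i=M_i$.

For $i\leq j$, the natural maps $M_i\to M_j$ on $\gr_0R$ are exactly the multiplications by elements of $R_{j-i}$. One sees this by evaluating on the generator of $R(-i)/R(-i)_{>j}$. So there are linear isomorphisms $g_i\colon R'_1\to R_1$ such that $x\in R'_1$ acts on $(\Theta M)_i$ as $g_i(x)$. Commutativity of $R'$ gives
$$g_{i+1}(y)g_i(x)=g_{i+1}(x)g_i(y)\qquad\text{in }R_2=S_2.$$
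By unique factorization, $g_{i+1}(x)$ is proportional to $g_i(x)$ for every $x$. Hence $g_{i+1}$ is a scalar multiple of $g_i$. After rescaling the identifications $(\Theta M)_i=M_i$, all the $g_i$ are equal to a single map $g$.

A form $q$ then acts on $\Theta M$ as $g(q)$ acts on $M$. Since $\Theta$ is an equivalence, $q$ vanishes in $R'$ if and only if $g(q)$ vanishes in $R$. Thus $g$ is an isomorphism $R'\to R$, and $\Theta$ is restriction of scalars. Now apply Lemma~\ref{extend} to $g_*^{-1}\Phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{aut}}
Let $\Phi\colon\cT\to\cT'$ be an exact equivalence. Put $m=\gcd(N,d)$ and $m'=\gcd(N',d')$. The group $L_m$ is generated by the class $(-N,N)$ of the Serre functor and the class $(0,1)$ of the shift, and it acts faithfully on isomorphism classes of objects by Lemma~\ref{extk}. Since $\Phi$ commutes with Serre functors and shifts, it induces an isomorphism $L_m\cong L'_{m'}$ matching these generators. The quotient of $L_m$ by $(0,1)$ has order $d/m$. Hence
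$$e:=d/m=d'/m',$$
and $e\geq2$ because $d\nmid N$. The isomorphism preserves $\phi$, which is the only homomorphism to $\mathbb Q$ sending $(0,1)$ to $1$.

We claim that $m=m'$. Otherwise, replacing $\Phi$ by its inverse if necessary, we may assume $m>m'$. Then $d=me\geq d'+e\geq5$. Put $E=\Phi(k)$. By Lemma~\ref{extk} we have $\End^0(E)=\CC$, and if $\lambda\in L'_{m'}\setminus\{0\}$ and $\End^\lambda(E)\neq0$, then
\begin{equation}\label{gap}
\phi(\lambda)\geq m(1-2/d)=m-2/e>1.
\end{equation}
So \eqref{vanishing} holds for $E$ and $m'$. Since $\phi(m',0)=2/e\leq1$, forms of degree $m'$ act as zero on $E$. In either alternative of Theorem~\ref{recognition} we get $\End^{(-m',m')}(E)\neq0$. But $\phi(-m',m')=m'-2/e$ is positive and less than $m-2/e$, which contradicts \eqref{gap}.

Thus $m=m'$ and $d=d'$. The value of $\phi$ on the Serre functor is $N(1-2/d)$, so $N=N'$. The twist $(m)$ is then the same combination of the Serre functor and the shift on both sides, and $\Phi$ commutes with it. By Propositions~\ref{image} and~\ref{standard}, $\Phi\cong g_*\la\lambda\ra$ for some $g$ and $\lambda$.

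For uniqueness, suppose $X=X'$ and $g_*\la\lambda\ra\cong\Id$. Evaluating on $k$ gives $\lambda=0$. An isomorphism $g_*\cong\Id$ acts on $k_0$ and $k_1$ by scalars. So $g$ acts by a scalar on $\Hom(k_0,k_1[1])=V$, and $g$ is the identity of $X$. This proves Theorem~\ref{main}.

The functors $g_*$ commute with twists and shifts, so $\Aut(\Ku(X))\cong\Aut(X)\times L$. Corollary~\ref{aut} follows, since $L\cong\ZZ\times\ZZ/\gcd(d,2)$.\qed

\section{Categorical Torelli theorem with a power of the rotation functor}\label{sec_power}
The Serre functor was needed above only to compare $(N,d)$ with $(N',d')$ and to find a twist that commutes with $\Phi$. So the remaining steps also apply when $d\mid N$.

\begin{proof}[Proof of Theorem~\ref{power}]
A standard equivalence commutes with $\Rot$. Conversely, suppose that $\Phi$ commutes with $(j)$, where $d\nmid j$. It also commutes with $(d)\cong[2]$, hence with $(m)$ for $m=\gcd(j,d)<d$. Propositions~\ref{image} and~\ref{standard} show that $\Phi$ is standard.
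\end{proof}

\section{Appendix: non-standard equivalences in the Calabi--Yau case}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $(d,N,s)$ be $(4,8,3)$ or $(3,12,5)$. In both cases the Serre functor is $[4]$. Let $U\subset V$ be a subspace of dimension $s$, hence of codimension $s+2$, and put $P=\CC[U]$. In both cases
$$\dim P_d=s(s+2),\qquad(s+2)(d-1)-s=3d.$$
Consider forms $\omega=\sum_{i\leq s+2}x_iq_i$ vanishing on $U$, and write $\bar q_i=q_i|_U$. Hochster and Laksov \cite{HL} proved that for general forms of equal degree, multiplication by linear forms has maximal rank. So for general $q_i$ the map
\begin{equation}\label{HL}
(\bar q_1,\dots,\bar q_{s+2})\colon P_1^{\oplus(s+2)}\to P_d
\end{equation}
is bijective. Its surjectivity says that the map $(g,\omega)\mapsto g^*\omega\in S_d$, with $g\in\mathrm{GL}(V)$ and $\omega|_U=0$, is a submersion at $(1,\omega)$. Hence a general $X$ contains a linear space $\PP(U)$ for which \eqref{HL} is bijective.

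Let $K_j$ be the $j$-th Koszul homology of $\bar q_1,\dots,\bar q_{s+2}$ over $P$, with its usual grading. By \eqref{koszul},
$$\Hom_\cT(P,P[b])=\bigoplus_{2l-j=b}(K_j)_{ld}.$$
The module $K_0$ has finite length, so $K_j=0$ for $j>2$. By local duality, $(K_2)_r$ is dual to $(K_0)_{3d-r}$. Also $K_j$ vanishes in degrees below $j(d-1)$. So the only possible contributions with $b\leq2$ are
$$(K_0)_0=\CC,\qquad(K_1)_d,\qquad(K_0)_d,\qquad(K_2)_{2d}\cong(K_0)_d^*.$$
The last three vanish because \eqref{HL} is bijective. By Serre duality, $P$ is a spherical object of dimension $4$.

The spherical twist $T$ in $P$ is a Fourier--Mukai autoequivalence with $T(P)\cong P[-3]$ \cite{ST}. Suppose $T\cong g_*\la\lambda\ra$. Since $\Aut(X)$ is finite, a positive power of $T$ is a shift. Evaluating it on $P$ gives $\phi(\lambda)=-3$. By Lemma~\ref{extk}, the second map in the triangle
$$\mathrm{RHom}(P,k)\otimes P\to k\to T(k)\cong k\la\lambda\ra$$
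is zero. So $k$ is a direct summand of a sum of shifts of $P$, and hence is itself a shift of $P$. This is impossible, since $\bigoplus_b\Hom(k,k[b])$ contains $\bigwedge^dV$ and so has dimension greater than $2$.
\end{proof}

\end{document}
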